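\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\cd}{\mathcal{C}^\dagger}
\newcommand{\Hb}{\overline{H}{}_b}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\title[Rotation sets and higher bounded cohomology]{Rotation sets and higher
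bounded cohomology of groups of surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We show that the identity components of the homeomorphism and diffeomorphism
groups of a closed orientable surface of genus $g\geq 1$ have
infinite-dimensional bounded cohomology in degree $3$, and in every degree from
$2$ to $6g-6$. Rotation sets allow us to recognize certain geodesic segments in
the fine curve graph of the torus. By reading these segments as letters, we
extend the bounded cocycles of a free subgroup to the whole group.

The extension theorem needs no discreteness. It applies to every action on a
hyperbolic graph that satisfies the criterion of Bestvina and Fujiwara.
\end{abstract}

\maketitle

\footnotesize
\tableofcontents
\normalsize

\section{Introduction}

\subsection{Surface homeomorphisms and bounded cohomology}
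Let $S$ be a connected surface and let $\Homeo_0(S)$ be its group of
isotopically trivial homeomorphisms. We write $\Diff_{c,0}(S)$ for the subgroup
of time-one maps of smooth isotopies with compact support in the interior.
Bowden, Hensel and Webb \cite{BHW22} proved that, for a closed orientable
surface of positive genus, these groups have infinite-dimensional bounded
cohomology in degree $2$. As far as we know, it has remained open whether they
carry any non-zero bounded class of higher degree. Our first theorem answers
this. The second one gives a criterion, in terms of rotation sets, which applies
to arbitrary groups of torus homeomorphisms.

\begin{maintheorem}\label{thm:main}
Let $G$ be a group with $\Diff_{c,0}(S)\leq G\leq \Homeo_0(S)$. The reduced
bounded cohomology $\Hb^n(G)$ is infinite-dimensional in each of the following
cases:
\begin{enumerate}
\item $S$ is the torus and $n\in\{2,3\}$;
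\item $S$ is compact, $\chi(S)<0$, and $2\leq n\leq 3|\chi(S)|$;
\item $\pi_1(S)$ is not finitely generated and $n\geq 2$.
\end{enumerate}
\end{maintheorem}

All groups are discrete and all coefficients are real. The bounded cohomology
$H^n_b(G)$ carries a natural seminorm, and $\Hb^n(G)$ is its quotient by the
classes of seminorm zero; see section~\ref{sec:bc}. The surface may be
non-orientable and may have boundary. For a closed orientable surface of genus
$g\geq2$, the range in (2) is $2\leq n\leq 6g-6$.

\begin{maintheorem}\label{thm:torus}
Let $G\leq\Homeo_0(T^2)$. Assume that two elements of $G$ have non-homothetic
rotation sets with non-empty interior. Then $G$ contains a free subgroup of rank
two whose bounded classes extend to $G$. In particular $\Hb^3(G)$ is
infinite-dimensional.
\end{maintheorem}

Here homotheties may have ratio of either sign. We say that \emph{the bounded
classes of $F\leq G$ extend to $G$} if, for every $n\geq 2$, the restriction map
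$H^n_b(G)\to H^n_b(F)$ has a bounded linear right inverse. For $F$ free of rank
two, Soma proved that $\Hb^3(F)$ is infinite-dimensional, and also that
$H^3_b(F)$ contains non-zero classes of seminorm zero \cite{Som97,Som98}. Each
group in Theorem~\ref{thm:main} also contains a free subgroup of rank two whose
bounded classes extend (Proposition~\ref{prop:pants}), so we get the following.

\begin{corollary}
For $G$ as in Theorem~\ref{thm:main} or Theorem~\ref{thm:torus}, the seminorm on
$H^3_b(G)$ is not a norm.
\end{corollary}

By \cite{MM85}, this means that the $2$-boundaries of $G$ admit no fillings of
linearly bounded $\ell^1$-norm.

Let us compare these statements with earlier work. Bounded cohomology has been
computed in all degrees for the transformation groups of the circle, the disk
and Euclidean spaces \cite{MN23,FMN24}; there it vanishes or is generated by an
Euler class. The degree two result of \cite{BHW22} was extended to surfaces with
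boundary in \cite{BHW24}, and for non-orientable surfaces we refer to
\cite{Boke26} and its references. Jia and Long \cite{JL26} constructed
quasimorphisms that detect homeomorphisms of subsurfaces. In degree three,
Brandenbursky and Marcinkowski \cite{BM22} found infinitely many independent
classes on \emph{measure-preserving} groups; see also \cite{Kim20,Bra26}. Their
cocycles are integrals with respect to the invariant measure, so the method does
not apply to $\Homeo_0(S)$. Frigerio, Pozzetti and Sisto \cite{FPS15} proved
that $\Hb^3$ is infinite-dimensional for acylindrically hyperbolic groups. These
groups are never simple, whereas $\Homeo_0(S)$ is simple when $S$ is closed.

\subsection{Recognizing axes by their rotation sets}
The group $\Homeo_0(T^2)$ acts on the fine curve graph $\cd(T^2)$ of
\cite{BHW22}. This is a Gromov-hyperbolic graph with one vertex for each
essential simple closed curve. An element is loxodromic exactly when its
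rotation set has non-empty interior \cite[Theorem~1.3]{BHMMW22}.

Let $f,g$ be loxodromic elements of a group $G$ acting on a hyperbolic space,
with fixed points $\xi^\pm(f)$ and $\xi^\pm(g)$ at infinity. Following Bestvina
and Fujiwara \cite{BF02}, we write $f\sim g$ if the pair $(\xi^-(f),\xi^+(f))$
lies in the closure of the $G$-orbit of $(\xi^-(g),\xi^+(g))$.

Hensel and Le Roux \cite{HLR25} found that loxodromic torus homeomorphisms have
a \emph{metric WPD property}. Roughly speaking, a long segment of the axis of
$f$ determines the corresponding power of $f$ up to a bounded error in the
universal cover, and hence determines the shape of the rotation set up to a
small error. We use this idea in the following form.

\begin{theorem*}[{\cite[Theorem 5]{HLR25}}]
If two loxodromic elements of $\Homeo_0(T^2)$ satisfy $f\sim g$, then $\Rot(f)$
and $\Rot(g)$, each divided by the corresponding translation length on
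$\cd(T^2)$, differ by a translation.
\end{theorem*}

In \cite{HLR25} this leads to free subgroups and to positive stable commutator
length. For us it provides an alphabet. If several maps have rotation sets of
different shapes, then long segments of their axes can be told apart wherever
they occur along a geodesic.

\begin{definition}
Four loxodromic elements $u_1,\dots,u_4$ form a \emph{recognizable family} if no
two of the eight elements $u_i^{\pm1}$ are related by $\sim$.
\end{definition}

\subsection{The extension theorem}
The next statement is the main technical result of the paper.

\begin{maintheorem}\label{thm:extension}
Let $G$ act by isometries on a geodesic hyperbolic space $X$, let $o\in X$, and
let $u_1,\dots,u_4$ be a recognizable family. For every large enough $N$, the
elements
\[ a=u_1^Nu_2^N,\qquad b=u_3^Nu_4^N \]
freely generate a subgroup $F$ whose bounded classes extend to $G$.

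More precisely, for $n\geq 2$ there are bounded linear maps
$\alpha\mapsto\widehat\alpha$, from bounded alternating $n$-cochains of $F$ to
bounded $G$-invariant functions on $X^{n+1}$, which commute with the coboundary
and satisfy
\[ \widehat\alpha(g_0o,\dots,g_no)=\alpha(g_0,\dots,g_n)
   \qquad\text{for all } g_0,\dots,g_n\in F. \]
\end{maintheorem}

The closest earlier result is the extension theorem of \cite{FPS15}, which
generalizes work of Hull and Osin in degree two \cite{HO13}. It assumes that the
subgroup is hyperbolically embedded. In Theorem~\ref{thm:extension}, translates
of the orbit $Fo$ may follow each other for an arbitrarily long time before they
separate, and the stabilizers of long segments may be uncountable.

Bestvina and Fujiwara showed that $H^2_b(G)$ is infinite-dimensional under the
hypothesis of the next corollary. The same hypothesis turns out to suffice in
degree three.

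\begin{corollary}\label{cor:bf}
Let $G$ act on a hyperbolic graph. Assume that there are loxodromic elements
$f\not\sim g$ with no common fixed point at infinity. Then $G$ contains a free
subgroup of rank two whose bounded classes extend to $G$. In particular
$\Hb^3(G)$ is infinite-dimensional.
\end{corollary}

\begin{proof}
Under this hypothesis, \cite[Proposition~2]{BF02} provides loxodromic elements
$u_1,u_2,\dots$ with $u_i\not\sim u_i^{-1}$, and $u_i\not\sim u_j^{\pm1}$ for
$i\neq j$. Apply Theorem~\ref{thm:extension} to the first four.
\end{proof}

\begin{proof}[Theorem~\ref{thm:torus} from Corollary~\ref{cor:bf}]
The two given elements $f,g$ are loxodromic on $\cd(T^2)$. By the theorem of
Hensel and Le Roux we have $f\not\sim g^{\pm1}$ in $\Homeo_0(T^2)$, and hence in
$G$. Two loxodromic elements with the same attracting fixed point are equivalent
\cite[Section~3.4]{HLR25}, so $f$ and $g$ have no common fixed point at
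infinity.
\end{proof}

\subsection{Ingredients of the proofs}
Along a geodesic of $X$, we write the letter $a$ whenever a long segment of type
$u_1$ is immediately followed by a long segment of type $u_2$, and similarly for
$a^{-1}$, $b$ and $b^{-1}$. Counting these letters would give quasimorphisms in
the style of \cite{Bro81,BF02}. We keep the whole word instead. Such word-valued
maps have been studied on free groups in \cite{HS16}.

Two difficulties arise. First, two geodesics that run side by side may disagree,
arbitrarily often, on whether a segment is long enough to count. We therefore
give each potential letter a weight, which is Lipschitz for a visual distance,
and keep the letters whose weight exceeds a random threshold. Disagreements then
become exponentially unlikely away from the branch points. This step is inspired
by the canonical representatives of Rips and Sela \cite{RS95} and by Mineyev's
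averaging \cite{Min01}.

Second, the words do not multiply correctly around a triangle, so we cannot
simply pull cocycles back. However, the words read between $n+1$ points are
products of a few common \emph{blocks}, and the blocks generate a free group.
Free groups have no homology in degrees at least two, so the method of acyclic
models supplies the missing fillings. Their norms are polynomial in the number
of blocks, which allows us to average over the threshold.

To pass to other surfaces, we use a covering space to attach to every pair of
pants $Y\subset S$ a homomorphism $\Homeo_0(S)\to\Homeo_0(T^2)$. We then find
maps supported in $Y$ whose images have triangular rotation sets. Thus we only
ever need the fine curve graph of the torus. Disjoint pairs of pants give
commuting free groups, and these detect cup products.

\subsection{Organization of the paper}
Sections~\ref{sec:bc} and~\ref{sec:hyp} gather what we need on bounded
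cohomology and on hyperbolic spaces. In section~\ref{sec:marks} we define the
word read between two points, and in section~\ref{sec:blocks} we cut these words
into blocks. Theorem~\ref{thm:extension} is proved in section~\ref{sec:ext}, and
Theorem~\ref{thm:main} in section~\ref{sec:pants}.
Section~\ref{sec:examples} contains examples and a question.

\section{Bounded cohomology}\label{sec:bc}

\subsection{Definition}
We refer to \cite{Fri17} for background. The bounded cohomology $H^n_b(\Gamma)$
of a group $\Gamma$ is computed by the bounded left-invariant functions
$\Gamma^{n+1}\to\RR$, with the simplicial coboundary $\partial^*$. The seminorm
of a class is the infimum of the sup norms of its representatives. Alternating
cochains give the same spaces and the same seminorms.

We denote by $C_n(\Gamma)$ the real vector space spanned by the tuples
$(g_0,\dots,g_n)$, modulo left translation and modulo the rule that a
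permutation acts by its sign. It carries the quotient $\ell^1$-norm, and bounded
alternating cochains are its bounded linear functionals. We write $[g]=(1,g)$,
so that $[g^{-1}]=-[g]$. If $P\leq\Gamma$, then $C_*(P)$ is a subcomplex of
$C_*(\Gamma)$.

\begin{theorem*}[{\cite{Bro81,Mit84,Som97}}]
If $F$ is free of rank two, then $\Hb^2(F)$ and $\Hb^3(F)$ are
infinite-dimensional.
\end{theorem*}

\subsection{Products}
Products of free groups are a classical source of bounded classes of high
degree, see for instance \cite{Loh17}. We need the following version.

\begin{lemma}[Products]\label{lem:product}
Let $\omega\in H^p_b(\Gamma)$ have positive seminorm. For every group $\Gamma'$
and every $q$, the map $\omega'\mapsto\omega\times\omega'$ from $H^q_b(\Gamma')$
to $H^{p+q}_b(\Gamma\times\Gamma')$ has a bounded linear left inverse.
\end{lemma}

\begin{proof}
Represent $\omega$ by an alternating cocycle $\alpha$. By the Hahn--Banach
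theorem, there is a bounded functional $z$ on the bounded $p$-cochains of
$\Gamma$ which vanishes on coboundaries and has $z(\alpha)=1$. Let
$\sigma\times\sigma'$ denote the shuffle product of ordered simplices. For a
bounded cochain $\beta$ of $\Gamma\times\Gamma'$, put
\[ (\beta/z)(\sigma')=z\big(\sigma\mapsto\beta(\sigma\times\sigma')\big). \]
This operation is bounded in each degree. The formula
$\partial(\sigma\times\sigma')=\partial\sigma\times\sigma'
+(-1)^p\sigma\times\partial\sigma'$ gives
$(\partial^*\beta)/z=(-1)^p\partial^*(\beta/z)$. If $\alpha'$ is alternating,
then only one shuffle contributes to
$(\alpha\times\alpha')(\sigma\times\sigma')$, which therefore equals
$\alpha(\sigma)\alpha'(\sigma')$. Hence $(\alpha\times\alpha')/z=\alpha'$.
\end{proof}

\subsection{Fillings in free groups}
Let $P$ be a free group with a given basis. A chain has \emph{diameter at most
$k$} if it is a combination of tuples of diameter at most $k$ in the Cayley
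tree.

\begin{lemma}[Filling lemma]\label{lem:filling}
There are linear maps $\mathsf h\colon C_n(P)\to C_{n+1}(P)$, $n\geq1$, and
constants $A_n$ independent of $P$, with the following properties.
\begin{enumerate}[i)]
\item If $z$ has diameter at most $k$, then so has $\mathsf hz$, and
$\|\mathsf hz\|_1\leq A_n(k+1)\|z\|_1$.
\item If $z$ is a cycle of degree at least $2$, or a $1$-chain whose class in
$H_1(P;\RR)$ vanishes, then $\partial\mathsf hz=z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work with alternating chains, without dividing by translations. Let
$\psi$ be the identity in degree $0$, let it send a pair to the sum of the
oriented edges of the geodesic joining it, and let it vanish in higher degrees.
This is an equivariant chain map, because the Cayley graph is a tree.

Put $\mathsf h=0$ in degree $0$. The group $P$ acts freely on its non-empty
finite subsets. In each orbit choose one ordered simplex
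$\sigma=(g_0,\dots,g_n)$, and define $\mathsf h\sigma$ inductively as the cone
with vertex $g_0$ over the cycle $\sigma-\psi\sigma-\mathsf h\partial\sigma$.
Extend equivariantly. Then
$\partial\mathsf h+\mathsf h\partial=\mathrm{id}-\psi$, and the vertices of
$\mathsf h\sigma$ lie in the convex hull of $\sigma$. On simplices of diameter
at most $k$, the norm of $\mathsf h$ is at most $b_n$, where $b_1=k+1$ and
$b_n=1+(n+1)b_{n-1}$. This gives i).

After dividing by translations, $\psi z$ vanishes for $z$ of degree at least
$2$, and in degree $1$ it is the expression of the homology class of $z$ in the
given basis. This gives ii).
\end{proof}

We fix these maps once and for all, for each finite rank and an ordered basis.

\section{Hyperbolic preliminaries}\label{sec:hyp}

Until the end of section~\ref{sec:ext}, we fix $G$, $X$, $o$ and $u_1,\dots,u_4$
as in Theorem~\ref{thm:extension}, and we put
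$U=\{u_1^{\pm1},\dots,u_4^{\pm1}\}$.

\subsection{Standard facts}
General references are \cite{BH99,GH90}. We write $(x\cdot y)_z$ for the Gromov
product. Choose $\delta\geq1$ so that geodesic triangles are $\delta$-thin, so
that
\begin{equation}\label{eq:four}
(x\cdot x'')_z\geq\min\{(x\cdot x')_z,(x'\cdot x'')_z\}-\delta,
\end{equation}
and so that every triple of points has a \emph{center}, that is, a point within
$\delta$ of every geodesic joining two of them.

There are $\epsilon>0$ and symmetric functions $\rho_z$ on $X\times X$, for
$z\in X$, which satisfy the triangle inequality, the identity
$\rho_{gz}(gx,gy)=\rho_z(x,y)$ for $g\in G$, and
\begin{equation}\label{eq:visual}
\tfrac12e^{-\epsilon(x\cdot y)_z}\leq\rho_z(x,y)\leq e^{-\epsilon(x\cdot y)_z}.
\end{equation}
They come from the usual chain construction of visual metrics, applied to points
of $X$; see \cite[Section~5]{Vai05}.

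We will use the local-to-global principle in the following form. Given $\kappa$,
if $(p_{j-1}\cdot p_{j+1})_{p_j}\leq\kappa$ for all $j$ and the distances
$d(p_j,p_{j+1})$ are large enough in terms of $\kappa$ and $\delta$, then
\begin{equation}\label{eq:broken}
(p_i\cdot p_k)_{p_j}\leq\kappa+2\delta\qquad\text{for all } i\leq j\leq k .
\end{equation}

\begin{lemma}[Parallel geodesics]\label{lem:parallel}
For every $R$ there is $C_0$ with the following property. Let $\cB\subset X$
contain four points $x,y,x',y'$ and a center of each triple of them. Let
$\sigma$ be a subsegment of $[x,y]$, possibly a point, with
$d(\sigma,\cB)\geq C_0$ and $d(\sigma,[x',y'])\leq5R$. Then, after possibly
exchanging $x'$ and $y'$, all points $z,z'$ within $5R$ of $\sigma$ satisfy
\begin{gather}
\min\{(x\cdot x')_z,\ (y\cdot y')_z\}\geq d(z,\cB)-C_0,\label{eq:par1}\\
\big|\big(d(x,z)-d(x,z')\big)-\big(d(x',z)-d(x',z')\big)\big|\leq C_0.
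\label{eq:par2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose first that $X$ is a tree. The convex hull of the four points is a finite
tree with vertices in $\cB$. The segment $\sigma$ lies in one of its edges, far
from both ends. Since $[x',y']$ comes close to $\sigma$, it contains this edge.
We name $x'$ and $y'$ so that it crosses the edge in the same direction as
$[x,y]$, and both estimates are then clear.

In general, apply the tree approximation theorem \cite[Chapter~2]{GH90} to the
four points, the endpoints of $\sigma$, and $z,z'$. All errors are bounded in
terms of $\delta$. The naming is the one for which $d(x,x')+d(y,y')$ is smaller,
so it does not depend on $z,z'$.
\end{proof}

\subsection{The type of a segment}
Let $u\in U$ and $r>0$. A geodesic segment $\gamma\colon I\to X$, parametrized
by length, \emph{has type $u$ with constant $r$} if there are $g\in G$ and a
non-decreasing function $k\colon I\to\ZZ$ such that
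\[ d(\gamma(\tau),gu^{k(\tau)}o)\leq r\qquad\text{for all }\tau\in I. \]
This property passes to subsegments. By the Morse lemma, the segments $[o,u^No]$
with $N\geq0$ have type $u$ with a constant independent of $N$.

\begin{lemma}[Types do not overlap]\label{lem:overlap}
For every $r$ there is $R_0$ such that a segment which has two distinct types
$u,v\in U$ with constant $r$ has length at most $R_0$.
\end{lemma}

\begin{proof}
Otherwise there are arbitrarily long such segments, for a fixed pair $u,v$.
Translate the $m$-th segment so that it follows the orbit $(u^ko)$, with its
midpoint within $r$ of $o$. It also follows an orbit $(g_mv^ko)$, and we may
reindex this orbit so that $d(o,g_mo)\leq2r$. At the terminal endpoint we get
$d(u^{k_m}o,g_mv^{l_m}o)\leq2r$, with $k_m,l_m\to+\infty$. The orbits are
uniform quasigeodesics, so $g_m\xi^+(v)\to\xi^+(u)$. The initial endpoints give
$g_m\xi^-(v)\to\xi^-(u)$ in the same way. Thus $u\sim v$, a contradiction.
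\end{proof}

If $u\neq v$, the initial segment of $[o,u^No]$ of length $(u^No\cdot v^No)_o$
has both types $u$ and $v$, with a uniform constant. Hence there is $\kappa$
such that
\begin{equation}\label{eq:kappa}
(u^No\cdot v^No)_o\leq\kappa\qquad\text{for all } N\geq0
\text{ and distinct } u,v\in U.
\end{equation}

\begin{lemma}[Corners]\label{lem:corner}
There is $r$ such that the following holds, all types being taken with constant
$r$.
\begin{enumerate}[i)]
\item Let $u,v\in U$ with $v\neq u^{-1}$, let $\ell>r+\kappa+2\delta$ and let
$N\geq0$. Assume that $(x\cdot u^{-N}o)_o\geq\ell$ and
$(y\cdot v^No)_o\geq\ell$. Then every geodesic $\gamma$ from $x$ to $y$ has a
time $\tau$ with $d(\gamma(\tau),o)\leq r$, such that $\gamma$ has type $u$ on
$[\tau-\ell+r,\tau]$ and type $v$ on $[\tau,\tau+\ell-r]$.
\item For $N$ large enough, let $v_1,\dots,v_m\in U$ with
$v_{j+1}\neq v_j^{-1}$, and put $p_j=v_1^N\cdots v_j^No$. Then every geodesic
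from $p_0$ to $p_m$ is a concatenation of segments of types $v_1,\dots,v_m$, the
$j$-th of which ends within $r$ of $p_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In i), the inequalities \eqref{eq:four} and \eqref{eq:kappa} give
$(x\cdot y)_o\leq\kappa+2\delta$. So $\gamma$ fellow travels $[x,o]\cup[o,y]$
with a uniform constant. On the two sides of $o$, this path fellow travels
$[u^{-N}o,o]$ and $[o,v^No]$ for length $\ell$. In ii), the estimate
\eqref{eq:broken} shows that the geodesic passes uniformly close to
$p_0,\dots,p_m$, in this order. In between, it fellow travels the segments
$[p_{j-1},p_j]$.
\end{proof}

\subsection{Choice of constants}
Take $r$ from Lemma~\ref{lem:corner}, then $R_0$ from Lemma~\ref{lem:overlap},
and put $R=R_0+2r+\delta$. Take $C_0$ from Lemma~\ref{lem:parallel}, and put
\[ D=C_0+20R,\qquad \ell=D+3R+\kappa,\qquad
   \eta=\tfrac14e^{-\epsilon(\ell+\delta)}. \]
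None of these constants depends on $N$. The exponent $N$ is chosen last, in
Lemma~\ref{lem:reading}.

\section{Marks and words}\label{sec:marks}

\subsection{Marks}
Let $F$ be the abstract free group on $a,b$. It maps to $G$ by the formulas of
Theorem~\ref{thm:extension}. The four \emph{letters} $a,a^{-1},b,b^{-1}$ map to
elements of the form $u^Nv^N$, where $(u,v)$ is respectively
\[ (u_1,u_2),\qquad(u_2^{-1},u_1^{-1}),\qquad(u_3,u_4),\qquad
   (u_4^{-1},u_3^{-1}). \]
We call $u$ and $v$ the \emph{first} and \emph{second type} of the letter. Note
that each element of $U$ appears exactly once in this list.

\begin{definition}
A \emph{mark} is a pair $\mu=(g,s)$, where $g\in G$ and $s$ is a letter. If $u$
is the first type of $s$, we put
\[ \mu^-=go,\qquad \mu^0=gu^No,\qquad \mu^+=gso, \]
and we call $\mu^0$ the \emph{position} of $\mu$. The mark \emph{lies along} a
pair $(x,y)\in X^2$ if
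\[ (x\cdot\mu^-)_{\mu^0}\geq\ell\qquad\text{and}\qquad
   (y\cdot\mu^+)_{\mu^0}\geq\ell . \]
\end{definition}

The group $G$ acts on marks by left multiplication, preserving letters. Every
oriented edge of the Cayley tree of $F$ defines a mark. The \emph{reverse} of
$\mu$ is $\bar\mu=(gs,s^{-1})$. It has the same position as $\mu$, and it lies
along $(y,x)$ exactly when $\mu$ lies along $(x,y)$. We say that two marks are
\emph{close} if they have the same letter and their positions are at distance at
most $R$.

\begin{lemma}[Separation lemma]\label{lem:separation}
Let $\mu,\nu$ lie along $(x,y)$. Then $\mu^0$ is within $R$ of every geodesic
$[x,y]$. Moreover, either $\mu$ and $\nu$ are close, or
$d(\mu^0,\nu^0)\geq D$.
\end{lemma}

\begin{proof}
Fix a geodesic from $x$ to $y$. Lemma~\ref{lem:corner}~i) provides times
$\tau_\mu,\tau_\nu$ on it, and gives the first assertion. Assume
$\tau_\mu\leq\tau_\nu$.

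If $\tau_\nu-\tau_\mu\leq R_0$, then $d(\mu^0,\nu^0)\leq R$. The segments
preceding the two times overlap for length at least $\ell-r-R_0>R_0$. So the two
letters have the same first type, and they are equal.

If $R_0<\tau_\nu-\tau_\mu<\ell-r-R_0$, then the segment following $\tau_\mu$
overlaps both the segment preceding $\tau_\nu$ and the segment following
$\tau_\nu$ for length more than $R_0$. These last two have distinct types, so
this contradicts Lemma~\ref{lem:overlap}.

In the remaining case, $d(\mu^0,\nu^0)\geq\ell-3r-R_0\geq D$.
\end{proof}

Thus closeness is an equivalence relation on the marks lying along $(x,y)$. We
call its classes the \emph{clusters} of $(x,y)$. The quantity $d(x,\mu^0)$
varies by at most $R$ within a cluster, and by at least $D-4R$ between two
distinct clusters. So there are finitely many clusters, and we order them by
this quantity. The clusters of $(y,x)$ are their reverses, in the opposite
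order.

\subsection{Weights}
Let $\beta\colon[0,\infty)\to[0,1]$ be equal to $1$ on $[0,\eta]$, equal to $0$
on $[2\eta,\infty)$, and affine in between. The \emph{weight} of a mark $\mu$
for the pair $(x,y)$ is
\[ w_\mu(x,y)=\min\big\{\beta(\rho_{\mu^0}(x,\mu^-)),\
   \beta(\rho_{\mu^0}(y,\mu^+))\big\}. \]
Weights are $G$-invariant, and $w_{\bar\mu}(y,x)=w_\mu(x,y)$. From
\eqref{eq:visual} we get
\begin{equation}\label{eq:slack}
w_\mu(x,y)>0\ \Longrightarrow\
\min\{(x\cdot\mu^-)_{\mu^0},\ (y\cdot\mu^+)_{\mu^0}\}\geq\ell+\delta,
\end{equation}
so marks of positive weight lie along $(x,y)$. The triangle inequality for
$\rho_{\mu^0}$ gives
\begin{equation}\label{eq:lip}
|w_\mu(x,y)-w_\mu(x',y')|\leq
\eta^{-1}\exp\big(-\epsilon\min\{(x\cdot x')_{\mu^0},(y\cdot y')_{\mu^0}\}\big).
\end{equation}

The \emph{height} $\hgt(K)$ of a cluster $K$ of $(x,y)$ is the supremum of
$w_\mu(x,y)$ over $\mu\in K$. For a threshold $t\in(0,1)$, let $M_t(x,y)$ be the
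set of marks with $w_\mu(x,y)>t$. It meets exactly the clusters of height more
than $t$. The letters of these clusters spell a word, and on the orbit of $F$
this is the expected word.

\begin{lemma}[Reading lemma]\label{lem:reading}
For $N$ large enough, the map $F\to G$ is injective, and the following holds for
all $g,g'\in F$. Let $\mu_1,\dots,\mu_m$ be the marks defined by the successive
edges from $g$ to $g'$ in the Cayley tree. Then $w_{\mu_i}(go,g'o)=1$ for each
$i$, the pair $(go,g'o)$ has exactly $m$ clusters, and the $i$-th one contains
$\mu_i$.
\end{lemma}

\begin{proof}
We may assume $g=1$. Replace each letter of the reduced word $g'$ by its two
types. We get a sequence $v_1,\dots,v_{2m}$ as in Lemma~\ref{lem:corner}~ii),
and points $p_j$ with $\mu_i^0=p_{2i-1}$. For $N$ large, the $2m$ segments given
by that lemma are longer than $\ell$. In particular $g'o\neq o$ if $m>0$. By
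\eqref{eq:broken},
\[ (p_0\cdot p_{j-1})_{p_j}=d(p_{j-1},p_j)-(p_0\cdot p_j)_{p_{j-1}}
   \geq d(p_{j-1},p_j)-\kappa-2\delta, \]
and symmetrically towards $p_{2m}$. So for $N$ large, independently of $g'$, the
marks $\mu_i$ have weight $1$. They lie in distinct clusters, in the given
order.

Let $\mu$ be any mark lying along $(o,g'o)$, and let $\tau_\mu$ be its time on
the geodesic. This time is at least $\ell-r$ away from both ends. If it were
more than $R_0$ away from all subdivision times, then by
Lemma~\ref{lem:overlap} both types of $\mu$ would equal the same $v_j$, which is
impossible. So $\tau_\mu$ is within $R_0$ of the end of the $j$-th segment for
some $0<j<2m$. By Lemma~\ref{lem:overlap} again, $v_j$ is the first type of
$\mu$. No first type is also a second type, so $j$ is odd. Hence $\mu^0$ is
within $R$ of some $\mu_i^0$, and $\mu$ belongs to the cluster of $\mu_i$.
\end{proof}

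We fix such an $N$ from now on.

\section{The block estimate}\label{sec:blocks}

\subsection{Symbols}
Fix $t\in(0,1)$ and a tuple $\bx=(x_0,\dots,x_n)$ of points of $X$. A
\emph{subtuple} is obtained by deleting some entries, possibly none. On the set
\[ M_t(\bx)=\bigcup_{i\neq j}M_t(x_i,x_j) \]
consider the equivalence relation generated by closeness. We call its classes
the \emph{symbols} of $\bx$. There are finitely many, and each has a
well-defined letter. Reversal of marks induces an involution $e\mapsto\bar e$ on
symbols. It inverts the letter, so it has no fixed point.

Let $\Pi(\bx)$ be the free group generated by the symbols, with
$\bar e=e^{-1}$. Sending each symbol to its letter defines a homomorphism
$\lambda\colon\Pi(\bx)\to F$.

The clusters of $(x_i,x_j)$ of height more than $t$, taken in order, define a
word $W_{ij}$ in the symbols. We do not reduce it. An \emph{occurrence} is a
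place in one of these words. The word $W_{ji}$ is the formal inverse of
$W_{ij}$.

If $\by$ is a subtuple of $\bx$, the inclusion $M_t(\by)\subset M_t(\bx)$
induces a map on symbols, and hence a homomorphism
$\iota\colon\Pi(\by)\to\Pi(\bx)$, which need not be injective. These maps are
compatible with each other and with $\lambda$. They send each word of $\by$,
symbol by symbol, to the corresponding word of $\bx$.

\subsection{Blocks}
\begin{definition}
A symbol $e$ of $\bx$ is \emph{regular} if the following two conditions hold.
\begin{enumerate}[(R1)]
\item All occurrences of $e$ in the words $W_{ij}$ are followed by one and the
same symbol, and likewise for $\bar e$.
\item In case $n=2$, the exponent sum of $e$ in $W_{01}W_{12}W_{20}$ is zero.
\end{enumerate}
A \emph{cut} of $\bx$ is the image of a non-regular symbol of some subtuple. A
\emph{run} is a maximal non-empty subword without cuts of some $W_{ij}$. A
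\emph{block} is a cut or a run.
\end{definition}

Every $W_{ij}$ is a concatenation of blocks. Let $k_t(\bx)$ be the least integer
$k\geq1$ such that, for every subtuple $\by$, each word of $\by$ consists of at
most $k$ blocks of $\by$. Let $P(\bx)\leq\Pi(\bx)$ be the subgroup generated by
the blocks of $\bx$.

\begin{lemma}[Algebra of blocks]\label{lem:blocks}~
\begin{enumerate}[i)]
\item The group $P(\bx)$ is a free factor of $\Pi(\bx)$. The blocks that are
non-trivial in $\Pi(\bx)$ form a basis of $P(\bx)$ together with its inverses.
\item If $\by$ is a subtuple, then $\iota$ sends each block of $\by$ to a
product of at most $k_t(\bx)$ blocks of $\bx$.
\end{enumerate}
\end{lemma}

\begin{proof}
The family of words is closed under formal inversion. So by (R1), a symbol which
is not a cut determines both its successor and its predecessor. Hence two runs
which share a symbol are equal as words, and no symbol is repeated within a run.
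A run containing both $e$ and $\bar e$ shares a symbol with its formal inverse,
so it is equal to it and is trivial in $\Pi(\bx)$. The other blocks come in
inverse pairs. Distinct pairs involve disjoint sets of generators of $\Pi(\bx)$,
and a block involves each of its generators once. So one block from each pair
gives part of a basis of $\Pi(\bx)$. This proves i).

The map $\iota$ sends cuts to cuts. So the decomposition of a word into blocks
of $\bx$ refines its decomposition into blocks of $\by$, which proves ii).
\end{proof}

We list the words $W_{ij}$ in lexicographic order of $(i,j)$. From each inverse
pair of non-trivial blocks we take the one that appears first, and we order
these by first appearance. This gives $P(\bx)$ a preferred ordered basis.

All these data depend only on which clusters have height more than $t$, and on
which pairs of clusters contain close marks of weights more than $t$. These are
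finitely many conditions, each of the form $t<t_0$. So for fixed $\bx$ the data
are piecewise constant in $t$.

\subsection{Counting blocks}
The words $W_{ij}$ can be arbitrarily long. The next proposition says that, for
most thresholds, they nevertheless consist of few blocks.

\begin{proposition}[Block estimate]\label{prop:blocks}
For all integers $n,p\geq1$,
\[ \sup_{\bx\in X^{n+1}}\int_0^1k_t(\bx)^p\,dt<\infty . \]
\end{proposition}

\begin{proof}
Fix $\bx$, and choose a geodesic between any two of its points. Let $\cB$
consist of the $x_i$ and of one center for each triple of them. We write $A$ for
constants which may depend on $n$ and on the data fixed so far, but not on $\bx$
or $t$. Put $C_1=C_0+\ell+\delta+5R$. A \emph{foot} of a mark lying along
$(x_i,x_j)$ is a point of $[x_i,x_j]$ nearest to its position.

For a cluster $K$ of some pair $(x_i,x_j)$, let $d(K)$ be the infimum of
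$d(\mu^0,\cB)$ over $\mu\in K$. The clusters of a pair are spaced out along its
geodesic, so
\begin{equation}\label{eq:count}
\text{for every $q\geq0$, at most $A(q+1)$ clusters have $d(K)\leq q$.}
\end{equation}

\medskip\noindent\emph{Step 1: if $\mu\in M_t(\bx)$ and $d(\mu^0,\cB)\geq C_1$,
then every mark in the symbol of $\mu$ has its position within $R$ of $\mu^0$.}

Say $\mu\in M_t(x_i,x_j)$, and let $\nu\in M_t(x_k,x_l)$ satisfy
$d(\mu^0,\nu^0)\leq2R$. Apply Lemma~\ref{lem:parallel} to these two pairs, with
$\sigma$ a foot of $\mu$. After possibly exchanging $k,l$ and replacing $\nu$ by
$\bar\nu$, we get that $(x_i\cdot x_k)_{\nu^0}$ and $(x_j\cdot x_l)_{\nu^0}$ are
at least $\ell+\delta$. By \eqref{eq:slack} and \eqref{eq:four}, the mark $\nu$
then lies along $(x_i,x_j)$. The separation lemma gives $d(\mu^0,\nu^0)\leq R$.
So a chain of close marks starting at $\mu$ never leaves the $R$-ball around
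$\mu^0$, as claimed.

Such a symbol occurs at most once in each word. By \eqref{eq:count}, every other
symbol occurs at most $A$ times. Hence every symbol has at most $A$ occurrences.

\medskip\noindent\emph{Step 2: generic thresholds.}

Put $\theta(K)=\eta^{-1}e^{-\epsilon(d(K)-C_0)}$. For $q\geq C_1$, call $t$
\emph{$q$-generic} if no cluster $K$ with $d(K)\geq q$ satisfies
\[ t<\hgt(K)\leq t+\theta(K). \]
By \eqref{eq:count}, the thresholds which are not $q$-generic have measure at
most
\begin{equation}\label{eq:tail}
\sum_{d(K)\geq q}\theta(K)\leq Ae^{-\epsilon q/2}.
\end{equation}
From now on, let $t$ be $q$-generic. Then \eqref{eq:lip} gives the following.

\begin{itemize}
\item[$(*)$] Let $K$ be a cluster of $(x,y)=(x_i,x_j)$ with $\hgt(K)>t$ and
$d(K)\geq q$. If a pair $(x',y')$ satisfies \eqref{eq:par1} at the positions of
all marks of $K$, then $K$ contains a mark of $M_t(x,y)\cap M_t(x',y')$.
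\end{itemize}

For each occurrence in a word $W_{ij}$, choose a mark of $M_t(x_i,x_j)$ in the
corresponding cluster, and a foot of this mark. Call the occurrence \emph{safe}
if it is not the last one of its word, and if the segment of $[x_i,x_j]$ from
its foot to the next foot is at distance at least $q+2R$ from $\cB$. These
segments have disjoint interiors and length at least $D-2R$. So at most $Aq$
occurrences are unsafe.

\medskip\noindent\emph{Step 3: if all occurrences of $e$ and $\bar e$ are safe,
then $e$ is regular.}

We first check (R1). Consider two occurrences of $e$, in $W_{ij}$ and $W_{kl}$,
with chosen marks $\mu$ and $\widetilde\mu$. Let $\nu$ and $\widetilde\nu$ be
the chosen marks of the next occurrences. Put
\[ \Delta=d(x_i,\nu^0)-d(x_i,\mu^0),\qquad
   \widetilde\Delta=d(x_k,\widetilde\nu^0)-d(x_k,\widetilde\mu^0). \]
By symmetry we may assume $D-4R\leq\Delta\leq\widetilde\Delta$.

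Let $\sigma\subset[x_i,x_j]$ join the feet of $\mu$ and $\nu$. Step~1 gives
$d(\mu^0,\widetilde\mu^0)\leq R$, so $[x_k,x_l]$ comes within $3R$ of $\sigma$.
Lemma~\ref{lem:parallel} therefore applies, with $(x',y')$ equal to $(x_k,x_l)$
or to $(x_l,x_k)$. By $(*)$, the clusters of $\mu$ and $\nu$ contain marks
$\mu_1$ and $\nu_1$ of $M_t(x_i,x_j)\cap M_t(x',y')$.

Suppose $(x',y')=(x_l,x_k)$. Then $\bar\mu_1$ and $\widetilde\mu$ both lie along
$(x_k,x_l)$, have different letters, and have positions within $2R$ of each
other. This contradicts the separation lemma. So $(x',y')=(x_k,x_l)$.

By \eqref{eq:par2}, the number $d(x_k,\nu_1^0)-d(x_k,\widetilde\mu^0)$ differs
from $\Delta$ by at most $C_0+2R$. Therefore
\[ d(x_k,\nu_1^0)-d(x_k,\widetilde\mu^0)>R,\qquad
   d(x_k,\nu_1^0)-d(x_k,\widetilde\nu^0)\leq C_0+2R<D-4R. \]
So, among the clusters of $(x_k,x_l)$, that of $\nu_1$ comes after that of
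$\widetilde\mu$ and does not come after that of $\widetilde\nu$. Its height is
more than $t$, so it is the cluster of $\widetilde\nu$. Hence $\nu$, $\nu_1$ and
$\widetilde\nu$ define the same symbol. The same argument applies to $\bar e$,
and (R1) follows.

Now let $n=2$. Condition (R2) does not depend on the numbering of the three
points, so we may assume that $e$ occurs in $W_{01}$, with chosen mark $\mu$ and
foot $z$. The point $z$ is within $\delta$ of $[x_0,x_2]$ or of $[x_2,x_1]$. The
two cases are symmetric, and we treat the first. Apply
Lemma~\ref{lem:parallel} with $\sigma=\{z\}$. Since $(x_0\cdot x_1)_z=0$, the
pair it provides is $(x',y')=(x_0,x_2)$. By $(*)$, the symbol $e$ occurs in
$W_{02}$. By \eqref{eq:par1} we have $(x_1\cdot x_2)_{\mu^0}>2R$, so
$[x_1,x_2]$ stays more than $2R$ away from $\mu^0$. With Step~1, this shows that
neither $e$ nor $\bar e$ occurs in $W_{12}$. By Step~1 again, each of $W_{01}$
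and $W_{02}$ contains only one occurrence of $e$ or $\bar e$. This proves (R2).

\medskip\noindent\emph{Step 4: conclusion.}

By Steps 2 and 3, the tuple $\bx$ has at most $Aq$ non-regular symbols. The same
arguments apply to each subtuple, with the same set $\cB$. So every subtuple has
at most $Aq$ cuts, and by Step~1 each cut occurs at most $A$ times. Hence
$k_t(\bx)\leq Aq$ whenever $t$ is $q$-generic. Together with \eqref{eq:tail},
this gives an exponential bound on the tail of $k_t(\bx)$ which is uniform in
$\bx$.
\end{proof}

\section{Extension of bounded cocycles}\label{sec:ext}

\subsection{A chain for each tuple}
Fix $t\in(0,1)$. We call a tuple \emph{flat} if each of its subtuples $\by$ with
three entries satisfies $W_{01}W_{12}=W_{02}$ in $\Pi(\by)$. Subtuples of flat
tuples are flat. We write $\partial_i\bx$ for the tuple $\bx$ with $x_i$
deleted.

\begin{lemma}\label{lem:chains}
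One can assign to each tuple $\bx\in X^{n+1}$, $n\geq1$, a chain
$\phi_t(\bx)\in C_n(\Pi(\bx))$ so that the following holds for $n\geq2$.
\begin{enumerate}[i)]
\item $\partial\phi_t(\bx)=\sum_i(-1)^i\iota_*\phi_t(\partial_i\bx)$.
\item The chain $\phi_t(\bx)$ belongs to $C_n(P(\bx))$. Its norm and its
diameter in $P(\bx)$ are at most $Q_n(k_t(\bx))$, where $Q_n$ is a polynomial
with non-negative coefficients depending only on $n$.
\item If $\bx$ is flat, then $\phi_t(\bx)=(1,W_{01},\dots,W_{0n})$.
\item The chain $\lambda_*\phi_t(\bx)\in C_n(F)$ depends only on the $G$-orbit
of $\bx$ and on $t$, and is piecewise constant in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=1$, write $W_{01}=e_1\cdots e_m$ and put
\[ \phi_t(x_0,x_1)=[W_{01}]-[e_1]-\dots-[e_m]. \]
The norm of this chain is not controlled, but its homology class is zero.

Now let $n\geq2$, assume that the chains of lower degree have been constructed,
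and put
\[ z=\sum_i(-1)^i\iota_*\phi_t(\partial_i\bx),\qquad k=k_t(\bx). \]

If $n=2$, then $z$ is the sum of $[W_{12}]-[W_{02}]+[W_{01}]$ and of a
combination of terms $[e]$. By (R2), only cuts survive in this combination. So
$z$ belongs to $C_1(P(\bx))$, with norm at most $3+3k$ and diameter at most $k$.
Its class vanishes in $H_1(\Pi(\bx);\RR)$. It therefore vanishes in
$H_1(P(\bx);\RR)$, because $P(\bx)$ is a free factor.

If $n\geq3$, then $z$ is a cycle, by property i) for the faces. By property ii)
for the faces and Lemma~\ref{lem:blocks}~ii), it belongs to $C_{n-1}(P(\bx))$,
with norm at most $(n+1)Q_{n-1}(k)$ and diameter at most $kQ_{n-1}(k)$.

If $\bx$ is not flat, we put $\phi_t(\bx)=\mathsf hz$, using the preferred basis
of $P(\bx)$. In both cases, the filling lemma gives i) and ii).

If $\bx$ is flat, we define $\phi_t(\bx)$ by the formula in iii). This chain has
norm at most $1$ and diameter at most $k$. Its boundary is $z$: for $n\geq3$
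because the faces are flat, and for $n=2$ because all exponent sums in
$W_{01}W_{12}W_{20}$ vanish.

Finally, the construction only uses the symbols and words of the subtuples, with
their letters and the maps $\iota$. An element $g\in G$ carries these data for
$\bx$ isomorphically to those for $g\bx$, and they are piecewise constant in
$t$. This gives iv).
\end{proof}

\subsection{Proof of the extension theorem}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
The group $F$ embeds in $G$ by Lemma~\ref{lem:reading}. For a bounded
alternating $n$-cochain $\alpha$ of $F$, with $n\geq2$, define
\[ \widehat\alpha(\bx)=\int_0^1\alpha\big(\lambda_*\phi_t(\bx)\big)\,dt . \]
This function is $G$-invariant by Lemma~\ref{lem:chains}~iv). By part ii) of the
same lemma,
\[ |\widehat\alpha(\bx)|\leq\|\alpha\|_\infty\int_0^1Q_n(k_t(\bx))\,dt, \]
and by Proposition~\ref{prop:blocks} the integral is bounded independently of
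$\bx$. Part i) gives $\partial^*\widehat\alpha=\widehat{\partial^*\alpha}$.

Let $\bx=(g_0o,\dots,g_no)$ with $g_i\in F$. By the reading lemma, for every $t$
the word $W_{ij}$ lists the symbols of the edges from $g_i$ to $g_j$ in the
Cayley tree. An oriented edge gives the same symbol in all the words, and the
opposite edge gives the inverse symbol. Since this also holds for subtuples,
$\bx$ is flat, and $\lambda(W_{0j})=g_0^{-1}g_j$. Part iii) now gives
$\widehat\alpha(\bx)=\alpha(g_0,\dots,g_n)$.

Evaluating $\widehat\alpha$ on the orbit $Go$, we obtain a bounded cochain of
$G$ that restricts to $\alpha$. For $n\geq3$ this operation preserves cocycles
and coboundaries, so it induces a bounded right inverse to the restriction map
on $H^n_b$. For $n=2$ we first choose representatives. Each class in $H^2_b(F)$
has a unique representative which is the coboundary of a homogeneous
quasimorphism. This representative is alternating, depends linearly on the
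class, and has at most twice its norm \cite[Section~2.4]{Cal09}. We extend this
representative.
\end{proof}

\section{Pairs of pants and rotation sets}\label{sec:pants}

\subsection{Triangles}
For a lift $\widetilde f$ of $f\in\Homeo_0(T^2)$, the rotation set consists of
all limits of sequences $(\widetilde f^{n_k}(z_k)-z_k)/n_k$ with
$n_k\to+\infty$. It is compact and convex \cite{MZ89}. Changing the lift
translates it, and inverting the map changes it into its opposite.

We take $T^2=\mathbb C/\ZZ[\zeta]$, where $\zeta=e^{2\pi i/3}$. Multiplication
by $\zeta$ has a set $Z\subset T^2$ of three fixed points, and generates a free
action of $\ZZ/3$ on $T^2\setminus Z$. The quotient is a sphere with three
punctures. For $v\in\ZZ[\zeta]\setminus\{0\}$, let $\Delta_v$ be the triangle
with vertices $v,\zeta v,\zeta^2v$. Kwapisz \cite{Kwa92} realized every rational
polygon as a rotation set. We need an equivariant realization of these
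triangles.

\begin{lemma}\label{lem:triangle}
There is a smooth isotopy, commuting with $\zeta$ and compactly supported in
$T^2\setminus Z$, whose time-one map $f_v$ has rotation set $\Delta_v$.
\end{lemma}

\begin{proof}
Choose $p$ so that the loop $p(\tau)=p+\tau v$, $\tau\in[0,1]$, avoids $Z$. At
each time the three points $\zeta^jp(\tau)$ are distinct. So for a small enough
radius, the three closed disks around them are always embedded, pairwise
disjoint, and disjoint from $Z$. Let $\varphi$ be a smooth radial function with
values in $[0,1]$, supported in the disk of this radius around $0$, with
$\varphi(0)=1$. Consider the time-dependent vector field
\[ V_\tau(z)=\sum_{j=0}^2\varphi\big(z-\zeta^jp(\tau)\big)\,\zeta^jv . \]
It is equivariant and takes its values in $\Delta_v$. So all displacements of
its lifted time-one map lie in $\Delta_v$, and so does the rotation set. The
point $\zeta^jp$ is fixed by $f_v$ and has displacement $\zeta^jv$. By
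convexity, the rotation set is all of $\Delta_v$.
\end{proof}

Put $v_i=(i+1)+\zeta$ for $i=1,\dots,4$. The arguments of these numbers are
distinct and lie in $(0,\pi/3)$. So no two of the eight triangles
$\pm\Delta_{v_i}$ are homothetic with positive ratio. The theorem of Hensel and
Le Roux quoted in the introduction gives the following.

\begin{corollary}\label{cor:family}
Any four elements of $\Homeo_0(T^2)$ with rotation sets
$\Delta_{v_1},\dots,\Delta_{v_4}$ form a recognizable family for the action of
$\Homeo_0(T^2)$ on $\cd(T^2)$.
\end{corollary}

We fix an essential simple closed curve $o\subset T^2\setminus Z$ as base point
of $\cd(T^2)$. Let $\Sigma\subset T^2$ be the complement of three small open
round disks centered at the points of $Z$. We choose the disks so small that the
interior of $\Sigma$ contains $o$ and the supports of the isotopies defining
$f_{v_1},\dots,f_{v_4}$.

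\subsection{From a pair of pants to the torus}
Let $S$ be a connected surface without boundary, and let $Y\subset S$ be an
\emph{essential pair of pants}, that is, a smooth compact $\pi_1$-injective
subsurface which is a sphere with three holes. The cover of $S$ associated with
$\pi_1(Y)$ is the union of a copy of $Y$ and three half-open annuli. So it is
diffeomorphic to $(T^2\setminus Z)/\langle\zeta\rangle$, by a diffeomorphism
sending $Y$ to $\Sigma/\langle\zeta\rangle$. We obtain a covering map
\[ T^2\setminus Z\longrightarrow S \]
which restricts to the quotient map $\Sigma\to Y$.

Let $f\in\Homeo_0(S)$. An isotopy from the identity to $f$ lifts to
$T^2\setminus Z$, and the lifted isotopy extends to $T^2$ by fixing $Z$. Denote
its time-one map by $\Theta_Y(f)$. The group $\pi_1(S)$ has trivial center, so
$f$ has only one lift to the universal cover which commutes with the deck group.
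Hence $\Theta_Y(f)$ does not depend on the isotopy, and
\[ \Theta_Y\colon\Homeo_0(S)\longrightarrow\Homeo_0(T^2) \]
is a homomorphism.

\begin{lemma}\label{lem:theta}~
\begin{enumerate}[i)]
\item There are $g_1,\dots,g_4\in\Diff_{c,0}(Y)$ such that $\Theta_Y(g_i)$ has
rotation set $\Delta_{v_i}$.
\item If $Y'\subset S$ is a subsurface disjoint from $Y$, then
$\Theta_Y(\Diff_{c,0}(Y'))$ fixes the curve $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
The isotopy defining $f_{v_i}$ descends to $Y$. Extend it by the identity to
$S$, and let $g_i$ be its time-one map. The lifted isotopy agrees with that of
$f_{v_i}$ on $\Sigma$, and preserves each of the three complementary disks.
Orbits in these disks are bounded in the plane, for both maps. So
$\Theta_Y(g_i)$ and $f_{v_i}$ have the same rotation set. For ii), an isotopy
supported in $Y'$ lifts to an isotopy which is the identity on $\Sigma$.
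\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We denote by $\mathrm{pr}_j\colon F^m\to F$ the projections.

\begin{proposition}\label{prop:pants}
Assume that $S$ has no boundary and contains $m\geq1$ pairwise disjoint
essential pairs of pants, or that $S=T^2$ and $m=1$. Then there are an embedding
$J\colon F^m\to\Diff_{c,0}(S)$ and bounded linear maps
\[ E_1,\dots,E_m\colon H^n_b(F)\longrightarrow H^n_b(\Homeo_0(S)),
   \qquad n\geq2, \]
such that $J^*E_j=\mathrm{pr}_j^*$ for each $j$.
\end{proposition}

\begin{proof}
For the torus, apply Theorem~\ref{thm:extension} to the family $u_i=f_{v_i}$,
which is recognizable by Corollary~\ref{cor:family}.

Otherwise, let $Y_1,\dots,Y_m$ be the pairs of pants. For each $j$, take
$g_1,\dots,g_4\in\Diff_{c,0}(Y_j)$ from Lemma~\ref{lem:theta}~i). Apply
Theorem~\ref{thm:extension} to the action of $\Homeo_0(T^2)$ on $\cd(T^2)$, with
base point $o$ and with $u_i=\Theta_{Y_j}(g_i)$. Define
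$J_j\colon F\to\Diff_{c,0}(Y_j)$ by $a\mapsto g_1^Ng_2^N$ and
$b\mapsto g_3^Ng_4^N$. It is injective, since $\Theta_{Y_j}J_j$ is. The supports
are disjoint, so the $J_j$ combine into an embedding $J$ of $F^m$.

Let $E_j$ be the extension map followed by $\Theta_{Y_j}^*$. Thus $E_j[\alpha]$
is represented by
\[ (f_0,\dots,f_n)\longmapsto
   \widehat\alpha\big(\Theta_{Y_j}(f_0)o,\dots,\Theta_{Y_j}(f_n)o\big). \]
By Lemma~\ref{lem:theta}~ii), for $\gamma\in F^m$ we have
$\Theta_{Y_j}(J\gamma)\,o=\Theta_{Y_j}(J_j\mathrm{pr}_j\gamma)\,o$. Hence this
cocycle pulls back under $J$ to $\mathrm{pr}_j^*\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $S$ has boundary, we restrict all maps to the interior. So we can apply
Proposition~\ref{prop:pants}, with $m=1$ in case (1), with $m=|\chi(S)|$ in case
(2), and with $m$ arbitrarily large in case (3). In each case we may assume
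$2\leq n\leq3m$. Write $n=n_1+\dots+n_k$, with $k=\lceil n/3\rceil\leq m$ and
$n_j\in\{2,3\}$. By discarding some pairs of pants we may assume $k=m$.

For $j<m$, choose a class $\omega_j\in H^{n_j}_b(F)$ of positive seminorm.
Consider the bounded linear map $H^{n_m}_b(F)\to H^n_b(G)$ given by
\[ \omega\longmapsto
   \big(E_1\omega_1\cup\dots\cup E_{m-1}\omega_{m-1}\cup E_m\omega\big)\big|_G . \]
The image of $J$ lies in $G$, and composing this map with $J^*$ gives
$\omega\mapsto\omega_1\times\dots\times\omega_{m-1}\times\omega$. By repeated
use of Lemma~\ref{lem:product}, the composition has a bounded left inverse. So
our map induces an injection of the infinite-dimensional space $\Hb^{n_m}(F)$
into $\Hb^n(G)$.
\end{proof}

\section{Examples and a question}\label{sec:examples}

\subsection{Shears}
On $\RR^2/\ZZ^2$, consider the classical shears
\[ f(x,y)=(x+\sin^2\pi y,\ y),\qquad g(x,y)=(x,\ y+\sin^2\pi x), \]
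which are also studied in \cite{HLR25}. For $p,q\geq1$, the displacements of
$g^qf^p$ lie in the rectangle $[0,p]\times[0,q]$. The four corners are the
displacements of the fixed points in $\{0,\frac12\}^2$, so this rectangle is the
rotation set. Theorem~\ref{thm:torus} applies to $gf$ and $gf^2$. Hence
$\Hb^3(G)$ is infinite-dimensional for every subgroup $G$ of $\Homeo_0(T^2)$
containing $f$ and $g$. This includes the identity component of the group of
real-analytic diffeomorphisms of the torus.

\subsection{Other actions}
Theorem~\ref{thm:extension} is not specific to surfaces. For example, the
Baumslag--Solitar group $\langle x,s\mid sx^2s^{-1}=x^3\rangle$ preserves an
orientation of the edges of its Bass--Serre tree. The axis of $s^kxs^{-1}x$
crosses, periodically, $k$ edges forwards and one edge backwards. For
$k=2,\dots,5$, these elements and their inverses give eight distinct periodic
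patterns, so they form a recognizable family. Hence this group has
infinite-dimensional $\Hb^3$, although it is not acylindrically hyperbolic.

\subsection{Higher degrees}
For a closed surface, Theorem~\ref{thm:main} covers only finitely many degrees.
The upper bound comes from the number of disjoint pairs of pants, and from the
fact that we only use classes of degree $2$ and $3$ on the free group.

\begin{question}
Let $S$ be a closed orientable surface of genus $g\geq1$. Is
$H^n_b(\Homeo_0(S))$ non-zero for some $n>\max(3,6g-6)$?
\end{question}

By Proposition~\ref{prop:pants}, if this space vanishes in some degree $n\geq2$,
then so does $H^n_b(F)$ for the free group $F$ of rank two.

\end{document}
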